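\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,top=33mm,bottom=27mm,left=22mm,right=22mm]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}

\newcommand{\E}{\mathbb E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\eps}{\varepsilon}
\newcommand{\CN}{\mathcal C_N}
\DeclareMathOperator{\Cov}{Cov}

\begin{document}

\title{On the speed of fronts in weakly random media: the $4/3$ law}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A front that advances at unit speed becomes faster when it is placed in a centred random flow, or when its local speed is randomly perturbed. Kerstein and Ashurst conjectured in 1992 that a perturbation of small amplitude $\eps$ increases the speed by order $\eps^{4/3}$, and Mayo and Kerstein later derived this law by a formal reduction to Burgers turbulence. We prove it in every dimension $d\ge2$, for bounded static media that have a finite range of dependence and are H\"older continuous with exponent greater than $1/2$. The speed is $1+\kappa\eps^{4/3}+O(\eps^{4/3+c})$, where $\kappa$ depends only on the covariance of the medium. It is positive in almost every direction unless the medium is a pure gradient flow. We also show that the law can fail for every H\"older exponent below $1/2$.
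\end{abstract}

\maketitle
{\small\textbf{Keywords:} Front propagation, G-equation, First-passage percolation, Weak disorder.}

\section{Introduction}

Given an integer $d\ge2$ and reals $\theta\in(0,1]$ and $\Lambda>0$, a \emph{medium} is a random pair of functions $a:\R^d\to\R$ and $V:\R^d\to\R^d$ with the following properties.
\begin{enumerate}
\item[(A1)] The law of $(a,V)$ is invariant under translations, $\E a(0)=0$ and $\E V(0)=0$.
\item[(A2)] For all $z,z'$ we have $|a(z)|+|V(z)|\le1$ and $|a(z)-a(z')|+|V(z)-V(z')|\le\Lambda|z-z'|^\theta$.
\item[(A3)] The restrictions of $(a,V)$ to two sets at distance at least $1$ are independent.
\end{enumerate}
Any other bound on the amplitude, and any other finite range of dependence, reduces to these by scaling. For $0<\eps\le1/4$, consider a front that moves along its normal with speed $1+\eps a$ and is carried by the flow $\eps V$. Started at $z$, it reaches $z'$ after the least time $T_\eps(z,z')$ in which one can go from $z$ to $z'$ along a trajectory $\gamma$ with
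\[
|\dot\gamma-\eps V(\gamma)|\le 1+\eps a(\gamma).
\]

This is Huygens' principle. For $V=0$ it describes first arrivals in geometrical optics and acoustics. For $a=0$ it is a basic model of a premixed flame in a stirred fluid. Its level set form $G_t+\eps V\cdot\nabla G+(1+\eps a)|\nabla G|=0$ is known as the G-equation; see the survey~\cite{XYR}.

Throughout, $C$ and $c$ are positive constants that depend only on $d,\theta,\Lambda$ and may change from line to line. The same holds for the constants implicit in $O(\cdot)$.

By the subadditive ergodic theorem, for each $v\in\R^d$ we have almost surely
\[
\mu_\eps(v):=\lim_{t\to\infty}\frac{T_\eps(0,tv)}t=\lim_{t\to\infty}\frac{\E T_\eps(0,tv)}t=\inf_{t>0}\frac{\E T_\eps(0,tv)}t .
\]
The function $\mu_\eps$ is subadditive, and $|v|/(1+\eps)\le\mu_\eps(v)\le|v|/(1-\eps)$. For a unit vector $e$, the front reaches the half-space $\{z\cdot e\ge t\}$ at time $(1+o(1))t/s_\eps(e)$, where
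\[
s_\eps(e)=\max_{|v|=1}\frac{v\cdot e}{\mu_\eps(v)}
\]
is the \emph{front speed}, called the turbulent flame speed in combustion. Trivially $|s_\eps(e)-1|\le\eps$. Our aim is to find the asymptotics of $s_\eps(e)-1$ as $\eps\to0$.

\vspace{0.3cm}
\emph{Related work.} Perturbation theory suggests a correction of order $\eps^2$, as in the formula of Clavin and Williams~\cite{CW}. Kerstein and Ashurst~\cite{KA92,KA94} conjectured, from a scaling argument and simulations, that in a random medium the true order is $\eps^{4/3}$. Mayo and Kerstein~\cite{MK07,MK08} derived this law for isotropic media. They rescaled the equation of the front and obtained in the limit the inviscid Burgers equation with white-in-time forcing, which identifies the prefactor with the ground state energy of a directed polymer. Both the exponent and this description of the constant are due to these authors.

Their derivation is at the level of rigour of theoretical physics. The rescaling describes the front over distances of order $\eps^{-2/3}$, whereas $s_\eps$ is defined by sending the distance to infinity at fixed $\eps$, in a medium unbounded in all directions. Exchanging the two limits requires estimates that are uniform in the distance.

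On the rigorous side, Nolen and Novikov~\cite{NN} and Cardaliaguet and Souganidis~\cite{CS} proved homogenization of the G-equation in random incompressible flows that need not be small, and~\cite{CS} also studies when the speed is enhanced. Armstrong, Cardaliaguet and Souganidis~\cite{ACS} obtained rates of homogenization for Hamilton--Jacobi equations with a finite range of dependence. These results concern a fixed medium. To our knowledge, even the order $\eps^{4/3}$ had not been proved. The same exponent has been established by multiscale arguments in a different problem, where a planar curve collects white noise from the area it encloses~\cite{DW,OPW}.

Our approach comes from the work of D\'iaz, Mitsche, Perarnau and P\'erez-Gim\'enez~\cite{DMPP} on random geometric graphs of unit density and large radius $r$. They showed that the graph distance between distant vertices exceeds the trivial bound by a relative error $O(r^{-4/3})$. Their method has two parts. A nearly shortest path is confined to a thin strip, in which the randomness becomes a sum of independent terms. Conversely, a good path can be built greedily inside a strip, balancing the quadratic cost of moving sideways against a random gain. We use both parts, and apply the first at all scales simultaneously.

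To state the result, fix a unit vector $e$ and put
\[
f=a+V\cdot e,\qquad K_e(y)=\int_\R\E\big[f(0)f(xe+y)\big]\,dx\quad(y\in e^\perp).
\]
Let $\xi_0,\xi_1,\dots$ be independent centred stationary Gaussian fields on $e^\perp$ with covariance $K_e$. For $0<h\le1$ define
\begin{equation}\label{eq:M}
M_{n,h}=\sup_{\substack{y_0,\dots,y_n\in e^\perp\\ y_0=y_n=0}}\ \sum_{b=0}^{n-1}\Big(\sqrt h\,\xi_b(y_b)-\frac{|y_{b+1}-y_b|^2}{2h}\Big),
\qquad
\kappa_h(e)=\lim_{n\to\infty}\frac{\E M_{n,h}}{nh}=\sup_{n}\frac{\E M_{n,h}}{nh}.
\end{equation}
The limit exists and equals the supremum because $\E M_{n,h}$ is superadditive in $n$. This is the variational problem behind the Burgers equation with random kicks (see~\cite{Bakhtin}). We can now state our main theorem.

\begin{theorem}\label{thm:main}
Let $d\ge2$.
\begin{enumerate}
\item[(i)] If $\theta>1/2$, then for every medium and every unit vector $e$ the limit $\kappa(e)=\lim_{h\to0}\kappa_h(e)$ exists, $0\le\kappa(e)\le C$, and
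\[
\big|s_\eps(e)-1-\kappa(e)\eps^{4/3}\big|+\big|\mu_\eps(e)-1+\kappa(e)\eps^{4/3}\big|\le C\eps^{4/3+(2\theta-1)/120}.
\]
\item[(ii)] In the same setting $\kappa(e)\ge K_e(0)^{2/3}/15$, and $\kappa(e)=0$ if and only if $K_e(0)=0$.
\item[(iii)] For every $\theta<1/2$ there are a medium with H\"older exponent $\theta$ and a direction $e$ such that $s_\eps(e)-1\ge c\,\eps^{2/(2-\theta)}$ for all small $\eps$. In particular $\eps^{-4/3}(s_\eps(e)-1)\to\infty$.
\end{enumerate}
\end{theorem}

The exponent arises as follows. Moving sideways by one unit over a distance $\ell$ costs an extra length of order $1/\ell$, and offers a random gain of order $\eps\sqrt\ell$. The two balance at $\ell=\eps^{-2/3}$, where the gain per unit length is $\eps^{4/3}$. To prove (i), we use confinement to strips to replace an arbitrary curve by segments parallel to $e$, slightly shorter than $\ell$. We then replace the integrals of the medium along these segments by Gaussian variables. Both steps have an error per unit length that does not depend on the distance travelled. Statements (ii) and (iii) follow from greedy constructions in a strip.

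\begin{remark}
(1) The medium need not be isotropic or incompressible. Its law affects the leading correction only through $K_e$.
(2) We have not optimized the exponent of the error term or the constant $1/15$.
(3) Some decorrelation assumption such as (A3) is necessary. If $V=0$ and $a\not\equiv0$ is constant along lines parallel to $e$, the correction has order $\eps$.
\end{remark}

The media for which the coefficient vanishes on a set of directions of positive measure can be described completely.

\begin{corollary}\label{cor:dichotomy}
If $\theta>1/2$, every medium satisfies exactly one of the following.
\begin{enumerate}
\item[(a)] For almost every $e$ we have $\kappa(e)>0$, and so $s_\eps(e)-1\sim\kappa(e)\eps^{4/3}$.
\item[(b)] Almost surely $a\equiv0$ and $V$ is a gradient. In this case $s_\eps(e)=1+O(\eps^2)$ for every $e$.
\end{enumerate}
\end{corollary}

For an isotropic medium $\kappa$ is constant, so (a) then holds in every direction. A bounded incompressible gradient field is constant by Liouville's theorem, and hence zero by (A1) and (A3). Thus the $4/3$ law holds in every direction for every nonzero isotropic incompressible flow in our class, and for every nonzero isotropic perturbation of the local speed.

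\section{Proof of Theorem~\ref{thm:main}}

We fix $e$ and write points as $(x,y)\in\R\times\R^{d-1}$, with $e=(1,0)$. Put $K=K_e$ and $R(z)=\E f(0)f(z)$. Then $|R|\le1$ and $R(z)=0$ for $|z|\ge1$, so $|K|\le2$ and $K(y)=0$ for $|y|\ge1$.

We begin by linearizing the travel time. The largest admissible speed at $z$ in a unit direction $\tau$ is
\[
\eps V\cdot\tau+\sqrt{(1+\eps a)^2-\eps^2|V|^2+\eps^2(V\cdot\tau)^2}=1+\eps(a+V\cdot\tau)+O(\eps^2),
\]
and it lies in $[1-\eps,1+\eps]$. For real $N>0$, let $\CN$ be the set of curves from $0$ to $Ne$ of length at most $2N$, parametrized by arc length. Longer curves are slower than the straight segment, since $2/(1+\eps)>1/(1-\eps)$. Define the \emph{excess} and the \emph{gain} of a curve by
\[
\Delta(\gamma)=\operatorname{length}(\gamma)-N,\qquad I(\gamma)=\int\big(a(\gamma)+V(\gamma)\cdot\dot\gamma\big)\,dt.
\]
Integrating the reciprocal of the speed gives, deterministically,
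\begin{equation}\label{eq:linear}
N-T_\eps(0,Ne)=\sup_{\gamma\in\CN}\big(\eps I(\gamma)-\Delta(\gamma)\big)+O(\eps^2N).
\end{equation}

Except in Subsection~\ref{ssec:iii}, we assume $\theta>1/2$ and set
\[
\delta=\frac{2\theta-1}4\in\Big(0,\frac14\Big],\qquad \alpha=\frac12+\delta<\theta .
\]
Let $\|X\|_{\psi_2}=\inf\{t>0:\E e^{X^2/t^2}\le2\}$ be the sub-Gaussian norm. A sequence $\zeta_0,\dots,\zeta_{n-1}$ of continuous random functions on $\R^{d-1}$ is \emph{regular} if the functions of even index are independent, those of odd index are independent, and for all $b,y,y'$
\[
\|\zeta_b(y)\|_{\psi_2}\le C,\qquad\|\zeta_b(y)-\zeta_b(y')\|_{\psi_2}\le C|y-y'|^\theta .
\]

We need two examples. The first is, for any real $\rho\ge1$,
\[
\zeta^\rho_b(y)=\rho^{-1/2}\int_{b\rho}^{(b+1)\rho}f(x,y)\,dx .
\]
The independence follows from (A3). For the two bounds, cut the interval of integration into $\lfloor\rho\rfloor$ equal parts, whose length is in $[1,2)$. The integrals of $f(\cdot,y)$ and of $f(\cdot,y)-f(\cdot,y')$ over a part are centred, and bounded by $2$ and $2\Lambda|y-y'|^\theta$ respectively. Now apply Hoeffding's inequality to the even parts and to the odd parts.

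The second example is the sequence $(\xi_b)$. The covariance of $\zeta_0^\rho$ tends to $K$ as $\rho\to\infty$. Hence $K$ is indeed a covariance, and $0\le K(0)-K(y)\le C|y|^{2\theta}$. So the fields $\xi_b$ have continuous versions and form a regular sequence.

For a regular sequence put
\[
S_b(y)=|\zeta_b(y)|+\sup_{0<|y'-y|\le1}\frac{|\zeta_b(y')-\zeta_b(y)|}{|y'-y|^\alpha},
\]
so that for all $y,y'$
\begin{equation}\label{eq:holder}
|\zeta_b(y)-\zeta_b(y')|\le\big(S_b(y)+S_b(y')\big)\min\{1,|y-y'|\}^\alpha .
\end{equation}
Our first tool bounds these quantities along all paths at once. It is a union bound of the kind used for greedy lattice animals~\cite{CGGK}.

\begin{lemma}\label{lem:animal}
For every regular sequence there is a random variable $Z\ge1$ with $\E Z^2\le C$ such that, for all $y_0,\dots,y_{n-1}\in\R^{d-1}$ and with $y_{-1}=0$,
\[
\sum_{b=0}^{n-1}S_b(y_b)^2\le Z\Big(n+\sum_{b=0}^{n-1}|y_b-y_{b-1}|\Big).
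\]
\end{lemma}

\begin{proof}
For $w\in\Z^{d-1}$, let $\bar S_b(w)$ be the supremum of $S_b$ on $w+[0,1)^{d-1}$. Let $D_i$ be the largest absolute increment of $\zeta_b$ between adjacent points of the grid $2^{-i}\Z^{d-1}$ in the cube $w+[-1,2]^{d-1}$. It is a maximum of at most $C2^{i(d-1)}$ variables, so $\|D_i\|_{\psi_2}\le C2^{-i\theta}\sqrt{i+1}$. By the chaining in Kolmogorov's continuity criterion, the $\alpha$-H\"older seminorm of $\zeta_b$ on this cube is at most $C\sum_{i\ge0}2^{i\alpha}D_i$. Since $\alpha<\theta$, we get $\|\bar S_b(w)\|_{\psi_2}\le C$.

Fix $c$ such that $\E\exp(2c\bar S_b(w)^2)\le2$ for all $b$ and $w$. For a lattice sequence $\mathbf w=(w_0,\dots,w_{n-1})$, let $\nu(\mathbf w)=n+\sum_b|w_b-w_{b-1}|$, where $w_{-1}=0$. Separating even and odd indices by Cauchy--Schwarz gives $\E\exp(c\sum_b\bar S_b(w_b)^2)\le2^n$. Therefore, for all $t$ larger than a constant,
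\[
\Pr\Big(\sup_{\mathbf w}\frac{\sum_b\bar S_b(w_b)^2}{\nu(\mathbf w)}>t\Big)
\le\sum_{\mathbf w}2^ne^{-ct\nu(\mathbf w)}
=\Big(2e^{-ct}\sum_{v\in\Z^{d-1}}e^{-ct|v|}\Big)^n\le4e^{-ct}.
\]
If $w_b$ is the coordinatewise integer part of $y_b$, then $\nu(\mathbf w)\le C(n+\sum_b|y_b-y_{b-1}|)$. So we may take $Z$ to be one plus a constant multiple of the supremum above.
\end{proof}

Our second tool compares the maximum of a locally dependent sum with that of a Gaussian vector. The method, interpolation applied to a smoothed maximum, is known~\cite{Chatterjee,CCK,Rollin}. We prove the form that we need.

\begin{lemma}\label{lem:gauss}
Let $\Gamma$ be a finite set and let $X_1,\dots,X_J$ be centred random vectors in $[-2,2]^\Gamma$. Suppose that any two subfamilies whose index sets are at distance at least $2$ are independent. Let $X=\sum_jX_j$, and let $Y$ be a centred Gaussian vector such that all entries of $\Cov X-\Cov Y$ have absolute value at most $D$. Then, for all $q\in\R^\Gamma$ and $\lambda>0$,
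\[
\Big|\E\max_\Gamma(X-q)-\E\max_\Gamma(Y-q)\Big|\le C\lambda^2J+\lambda D+\lambda^{-1}\log|\Gamma| .
\]
\end{lemma}

\begin{proof}
Let $\Phi(z)=\lambda^{-1}\log\sum_{g\in\Gamma}e^{\lambda(z_g-q_g)}$, so that $0\le\Phi(z)-\max(z-q)\le\lambda^{-1}\log|\Gamma|$. The derivatives $\Phi''$ and $\Phi'''$ are $\lambda$ times the covariance and $\lambda^2$ times the third central moment, under the probability measure on $\Gamma$ proportional to $e^{\lambda(z_g-q_g)}$. Hence
\begin{equation}\label{eq:Phi}
\sum_{g,g'}|\partial_g\partial_{g'}\Phi|\le2\lambda,\qquad|\Phi'''[u,v,w]|\le8\lambda^2\|u\|_\infty\|v\|_\infty\|w\|_\infty .
\end{equation}
Take $Y$ independent of the $X_j$, and put $P=\sqrt t\,X+\sqrt{1-t}\,Y$ for $0<t<1$. Gaussian integration by parts gives
\begin{equation}\label{eq:interp}
2\frac d{dt}\E\Phi(P)=\frac1{\sqrt t}\sum_j\E\,\Phi'(P)[X_j]-\big\langle\E\Phi''(P),\Cov Y\big\rangle .
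\end{equation}
Let $A_j=\sum_{|i-j|\le1}X_i$ and $B_j=\sum_{|i-j|\le2}X_i$. The vector $X_j$ is centred and independent of $P-\sqrt tA_j$, so $\E\,\Phi'(P-\sqrt tA_j)[X_j]=0$. By Taylor's formula and~\eqref{eq:Phi},
\[
\frac1{\sqrt t}\E\,\Phi'(P)[X_j]=\E\,\Phi''(P-\sqrt tB_j)[X_j,A_j]+O(\lambda^2).
\]
The pair $(X_j,A_j)$ is independent of $P-\sqrt tB_j$, so we may replace it by a copy independent of everything else. After this, replacing $P-\sqrt tB_j$ by $P$ costs another $O(\lambda^2)$. Thus the right-hand side equals $\langle\E\Phi''(P),\E X_jA_j^{\mathsf T}\rangle+O(\lambda^2)$. Since $\sum_j\E X_jA_j^{\mathsf T}=\Cov X$, the expression in~\eqref{eq:interp} has absolute value at most $2\lambda D+C\lambda^2J$. Integrating over $t$ proves the lemma.
\end{proof}

\subsection{Proof of statement (i)}

We use the notation
\[
\ell=\eps^{-2/3},\qquad U=N/\ell^2=N\eps^{4/3},\qquad\beta=\beta(\gamma)=\Delta(\gamma)/U .
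\]
Let $\gamma$ be a curve from $0$ to $Ne$, parametrized by arc length. For $0\le x<N$, let $t(x)$ be the first time at which its first coordinate equals $x$, and let $t(N)$ be its final time. Write $\gamma(t(x))=(x,y(x))$, so that $y(0)=y(N)=0$. For $x<x'$, the excess of the piece between $t(x)$ and $t(x')$ is
\begin{equation}\label{eq:excess}
\Delta[x,x']=t(x')-t(x)-(x'-x)=\frac12\int_{t(x)}^{t(x')}|\dot\gamma-e|^2\,dt .
\end{equation}
It is nonnegative and additive over adjacent intervals. Note that we do not assume that $\gamma$ moves monotonically in the direction $e$.

The next lemma is our version of the strip lemma of~\cite{DMPP}.

\begin{lemma}\label{lem:strip}
Let $\gamma\in\CN$, and let $\rho\ge1$ be such that $N/\rho$ is an integer. Put $t_b=t(b\rho)$, $y_b=y(b\rho)$, $\Delta_b=\Delta[b\rho,(b+1)\rho]$ and $w_b=\sqrt{2\Delta_b(\rho+\Delta_b)}$. Then
\[
\int_{t_b}^{t_{b+1}}|\dot\gamma-e|\,dt\le w_b,\qquad|\gamma(t_b+s)-(b\rho+s,y_b)|\le w_b\quad(0\le s\le\rho+\Delta_b).
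\]
Moreover,
\[
\sum_b|y_{b+1}-y_b|\le\sum_bw_b\le2\sqrt\beta\,\frac N\ell,\qquad\sum_b\min\{1,|y_{b+1}-y_b|\}^2\le3\rho\,\Delta(\gamma).
\]
\end{lemma}

\begin{proof}
The first bound follows from~\eqref{eq:excess} by Cauchy--Schwarz, and the second by integrating $\dot\gamma-e$. In particular $|y_{b+1}-y_b|\le w_b$. By Cauchy--Schwarz again, and since $\Delta=\Delta(\gamma)\le N$,
\[
\sum_bw_b\le\sqrt{2\Delta(N+\Delta)}\le2\sqrt{N\Delta}=2\sqrt\beta\,N/\ell .
\]
Finally, with $u=\min\{1,|y_{b+1}-y_b|\}\le\rho$ we have $\Delta_b\ge\sqrt{\rho^2+u^2}-\rho\ge u^2/(3\rho)$.
\end{proof}

Replacing each piece of $\gamma$ by the axis of its strip leads to the quantity
\[
I_\rho(\gamma)=\sum_{b=0}^{N/\rho-1}\int_{b\rho}^{(b+1)\rho}f(x,y(b\rho))\,dx=\sqrt\rho\sum_b\zeta_b^\rho(y(b\rho)).
\]
We show that it approximates the gain of every curve as long as $\rho$ is small compared with $\ell$.

\begin{proposition}\label{prop:freeze}
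Let $m=h\ell\in[1,\ell]$, and let $N\ge\ell$ be an integer multiple of $m$. There is a random variable $W\ge1$ with $\E W^4\le C$ such that, for all $\gamma\in\CN$,
\begin{align}
\eps|I(\gamma)-I_m(\gamma)|&\le Wh^\delta(1+\beta)^{5/8}U,\label{eq:freeze}\\
\eps\max\{|I(\gamma)|,|I_m(\gamma)|\}&\le W(1+\beta)^{5/8}U.\label{eq:apriori}
\end{align}
Consequently,
\begin{equation}\label{eq:sups}
\E\Big|\sup_{\CN}(\eps I-\Delta)-\sup_{\CN}(\eps I_m-\Delta)\Big|\le Ch^\delta U .
\end{equation}
\end{proposition}

\begin{proof}
Choose $j\ge0$ with $m2^{-j}\in[1,2)$. We first compare $I$ with $I_\rho$ for $\rho=m2^{-j}$, using the notation of Lemma~\ref{lem:strip}. The integrand of $I$ is $f(\gamma)+V(\gamma)\cdot(\dot\gamma-e)$. On the piece $b$, the second term contributes at most $w_b$ in absolute value. The first term contributes at most $\Delta_b\le w_b$ during the last $\Delta_b$ units of time. At time $t_b+s$ with $s\le\rho$, it differs from $f(b\rho+s,y_b)$ by at most $\Lambda w_b^\theta$. There are at most $N$ pieces, so H\"older's inequality gives
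\[
|I-I_\rho|\le C\sum_b(w_b+w_b^\theta)\le CN\Big(\frac{\sqrt\beta}\ell+\Big(\frac{\sqrt\beta}\ell\Big)^{\theta}\Big).
\]
Since $\eps N=\ell^{1/2}U$ and $\ell^{1/2-\theta}\le\ell^{-\delta}\le h^\delta$, we obtain
\begin{equation}\label{eq:bottom}
\eps|I-I_{m2^{-j}}|\le Ch^\delta(1+\beta)^{1/2}U .
\end{equation}

Next let $\rho=m2^{-i}$ with $1\le i\le j$, and put $p=N/\rho$ and $y_b=y(b\rho)$. Then
\[
I_\rho-I_{2\rho}=\sqrt\rho\sum_{b<p,\ b\ \mathrm{odd}}\big(\zeta_b^\rho(y_b)-\zeta_b^\rho(y_{b-1})\big).
\]
Let $Z_i$ be the variable that Lemma~\ref{lem:animal} provides for $(\zeta_b^\rho)_{b<p}$. Apply that lemma to the sequences $(y_b)$ and $(y_{b-1})$. Each has total variation at most $2\sqrt\beta N/\ell\le2\sqrt\beta\,p$, so
\[
\sum_{b<p}\big(S_b(y_b)+S_b(y_{b-1})\big)^2\le CZ_i\,p\,(1+\beta)^{1/2}.
\]
By concavity and the last bound of Lemma~\ref{lem:strip},
\[
\sum_{b<p}\min\{1,|y_b-y_{b-1}|\}^{2\alpha}\le p\Big(\frac{3\rho\Delta}p\Big)^\alpha=p\Big(\frac{3\beta\rho^2}{\ell^2}\Big)^\alpha .
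\]
We combine these through~\eqref{eq:holder} and Cauchy--Schwarz. As $\eps\sqrt\rho\,p=(\rho/\ell)^{-1/2}U$ and $\frac14+\frac\alpha2\le\frac58$, the result is
\[
\eps|I_\rho-I_{2\rho}|\le C\sqrt{Z_i}\,(\rho/\ell)^{\alpha-1/2}(1+\beta)^{5/8}U=C\sqrt{Z_i}\,2^{-i\delta}h^\delta(1+\beta)^{5/8}U .
\]
Summing over $i$ and adding~\eqref{eq:bottom} proves~\eqref{eq:freeze} with the variable $C(1+\sum_i2^{-i\delta}\sqrt{Z_i})$. Its fourth moment is bounded, by Minkowski's inequality.

For~\eqref{eq:apriori}, take $p=\lceil N/\ell\rceil$ and $m'=N/p\in[\ell/2,\ell]$. Lemmas~\ref{lem:animal} and~\ref{lem:strip} and Cauchy--Schwarz give
\[
\eps|I_{m'}|\le\eps\sqrt{m'}\,p\sqrt{Z(1+2\sqrt\beta)}\le C\sqrt Z\,(1+\beta)^{1/4}U .
\]
Applying~\eqref{eq:freeze} for $m'$ bounds $I$, and applying it for $m$ then bounds $I_m$. We let $W$ be the sum of the three random factors involved.

Finally, let $F$ be either $\eps I-\Delta$ or $\eps I_m-\Delta$, and let $\gamma_0$ be the straight segment. By~\eqref{eq:apriori}, $F(\gamma)\ge F(\gamma_0)$ implies $\beta\le2W(1+\beta)^{5/8}$, and hence $1+\beta\le(3W)^{8/3}$. Both suprema in~\eqref{eq:sups} may therefore be restricted to the curves satisfying this last inequality. By~\eqref{eq:freeze} they differ by at most $W(3W)^{5/3}h^\delta U$, and~\eqref{eq:sups} follows.
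\end{proof}

We are left with a problem in discrete time. Let $\mathcal Y$ be the set of sequences $\mathbf y=(y_0,\dots,y_n)$ in $\R^{d-1}$ with $y_0=y_n=0$, and write $v_b=y_{b+1}-y_b$ for their steps. For a regular sequence $\zeta$ define
\[
H^\zeta(\mathbf y)=\sum_{b<n}\big(\sqrt h\,\zeta_b(y_b)-\phi(v_b)\big),\qquad
Q^\zeta(\mathbf y)=\sum_{b<n}\Big(\sqrt h\,\zeta_b(y_b)-\frac{|v_b|^2}{2h}\Big),
\]
where $\phi(v)=\frac mh\big(\sqrt{m^2+|v|^2}-m\big)$. Thus $M_{n,h}=\sup_{\mathcal Y}Q^\xi$. For $N=nm$ and $m=h\ell$ we also have
\begin{equation}\label{eq:polygon}
\ell\,\sup_{\CN}(\eps I_m-\Delta)=\sup_{\mathcal Y}H^{\zeta^m}.
\end{equation}
Indeed, $I_m$ depends only on the points $y_b=y(bm)$, and $\ell\eps\sqrt m=\sqrt h$. Given these points, the excess is least for the polygon with vertices $(bm,y_b)$, for which $\ell\Delta=\sum_b\phi(v_b)$. Polygons longer than $2N$ do worse than the straight segment, because $|I_m|\le N$.

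The next lemma removes long steps and reduces both problems to the same finite set. Let $\Gamma$ be the set of sequences in $\mathcal Y$ that take values in $(dm)^{-1}\Z^{d-1}$ and satisfy $|v_b|\le3m^{1/3}$ for all $b$. For $m\ge1$ we have $\log|\Gamma|\le Cn\log(2m)$.

\begin{lemma}\label{lem:finite}
Let $n$ be a power of $2$, let $m\ge1$ and let $m^{-1/2}\le h\le1$. For every regular sequence $\zeta$, with $Z$ as in Lemma~\ref{lem:animal}, we have $\sup_{\mathcal Y}H^\zeta\le8Zn$ and
\[
\max_\Gamma Q^\zeta\le\sup_{\mathcal Y}Q^\zeta\le\sup_{\mathcal Y}H^\zeta\le\max_\Gamma Q^\zeta+CZ^{3/2}nm^{-1/6}.
\]
\end{lemma}

\begin{proof}
The function $\phi$ is convex, vanishes at $0$, and is at least $1/3$ on the unit sphere. This and the Taylor expansion of the square root give
\begin{equation}\label{eq:phi}
|v|\le1+3\phi(v),\qquad0\le\frac{|v|^2}{2h}-\phi(v)\le\frac{|v|^4}{8hm^2}.
\end{equation}
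The first two inequalities of the display in the lemma follow.

Let $\mathbf y\in\mathcal Y$ satisfy $H^\zeta(\mathbf y)\ge H^\zeta(\mathbf 0)$, and put $u=\frac1n\sum_b|v_b|$. By Lemma~\ref{lem:animal},
\[
\sum_b\phi(v_b)\le\sum_b\big(S_b(y_b)+S_b(0)\big)\le2n\sqrt{Z(1+u)}.
\]
By~\eqref{eq:phi} we get $1+u\le2+6\sqrt{Z(1+u)}\le8\sqrt{Z(1+u)}$. Hence
\begin{equation}\label{eq:u}
1+u\le64Z,\qquad\sum_bS_b(y_b)^2\le64Z^2n,
\end{equation}
and in particular $H^\zeta(\mathbf y)\le8Zn$.

We now apply a Calder\'on--Zygmund decomposition to the steps. Put $\sigma=m^{1/3}$, and call a dyadic subinterval of $\{0,\dots,n-1\}$ \emph{heavy} if the mean of $|v_b|$ over it exceeds $\sigma$. On each maximal heavy interval, replace all the steps by their vector mean. Call the resulting sequence $\mathbf y'\in\mathcal Y$.

All steps of $\mathbf y'$ have length at most $2\sigma$. This is clear outside the heavy intervals. On a maximal heavy interval it holds because the parent interval is not heavy, unless the whole interval is heavy, in which case $\mathbf y'=\mathbf 0$. By convexity, neither $\sum_b|v_b|$ nor $\sum_b\phi(v_b)$ has increased, so the second bound in~\eqref{eq:u} also holds for $\mathbf y'$. The two sequences differ in at most $nu/\sigma$ places. By Cauchy--Schwarz,
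\[
H^\zeta(\mathbf y)-H^\zeta(\mathbf y')\le2\sqrt{(nu/\sigma)\cdot64Z^2n}\le128Z^{3/2}nm^{-1/6}.
\]
By~\eqref{eq:phi} and $h\ge m^{-1/2}$,
\[
H^\zeta(\mathbf y')-Q^\zeta(\mathbf y')\le\frac{2n\sigma^4}{hm^2}\le2nm^{-1/6}.
\]
Finally, round each $y_b'$ to a nearest point of $(dm)^{-1}\Z^{d-1}$. Points move by at most $1/(2m)$ and steps change by at most $1/m$, so we obtain a sequence $\mathbf y''\in\Gamma$. It satisfies
\[
Q^\zeta(\mathbf y')-Q^\zeta(\mathbf y'')\le m^{-\alpha}\sum_bS_b(y_b')+\frac{5n\sigma}{2hm}\le8Znm^{-1/2}+3nm^{-1/6}.
\]
Adding the last three estimates completes the proof.
\end{proof}

\begin{proposition}\label{prop:main}
If $\ell^{-1/9}\le h\le1$, then $\big|\eps^{-4/3}(1-\mu_\eps(e))-\kappa_h(e)\big|\le Ch^\delta$.
\end{proposition}

\begin{proof}
Put $m=h\ell$. Then $m\ge1$, and $h\ge m^{-1/2}$ because $h^3\ell\ge1$. Let $n$ be a power of $2$ with $N=nm\ge\ell$. For $\mathbf y\in\Gamma$ define
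\[
X(\mathbf y)=\sqrt m\sum_{b<n}\zeta_b^m(y_b)=\int_0^Nf(x,y_{\lfloor x/m\rfloor})\,dx,\qquad Y(\mathbf y)=\sqrt m\sum_{b<n}\xi_b(y_b).
\]
Cutting $[0,N]$ into $J=\lfloor N\rfloor$ equal intervals writes $X$ as a sum of the kind required in Lemma~\ref{lem:gauss}. The covariances are
\begin{align*}
\E X(\mathbf y)X(\mathbf y')&=\int_0^N\!\!\int_0^NR\big(x'-x,\,y'_{\lfloor x'/m\rfloor}-y_{\lfloor x/m\rfloor}\big)\,dx'\,dx,\\
\E Y(\mathbf y)Y(\mathbf y')&=\int_0^NK\big(y'_{\lfloor x/m\rfloor}-y_{\lfloor x/m\rfloor}\big)\,dx .
\end{align*}
If $x$ is at distance at least $1$ from $m\Z$, the inner integral in the first line equals the integrand in the second. The remaining values of $x$ have measure at most $2n$, and both quantities are bounded by $2$. So we may take $D=8n$.

Let $q(\mathbf y)=\sqrt{m/h}\sum_b|v_b|^2/(2h)$. Then $Q^{\zeta^m}=\sqrt{h/m}\,(X-q)$ and $Q^\xi=\sqrt{h/m}\,(Y-q)$ on $\Gamma$. Lemma~\ref{lem:gauss} with $\lambda=m^{-1/3}$ yields
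\[
\Big|\E\max_\Gamma Q^{\zeta^m}-\E\max_\Gamma Q^\xi\Big|\le Cnm^{-1/6}\log(2m).
\]
By Lemma~\ref{lem:finite}, applied to $\zeta^m$ and to $\xi$, the same bound holds for $|\E\sup_{\mathcal Y}H^{\zeta^m}-\E M_{n,h}|$.

We combine this with~\eqref{eq:linear}, \eqref{eq:sups} and~\eqref{eq:polygon}. Since $\ell U=nh$ and $\eps^2N=U/\ell\le h^\delta U$, we get
\[
\Big|\frac{N-\E T_\eps(0,Ne)}{N\eps^{4/3}}-\frac{\E M_{n,h}}{nh}\Big|\le Ch^\delta+Ch^{-1}m^{-1/6}\log(2m).
\]
Here $h^{-1}m^{-1/6}=h^{-7/6}\ell^{-1/6}\le\ell^{-1/27}$, whereas $h^\delta\ge\ell^{-1/36}$. So the right-hand side is at most $Ch^\delta$, uniformly in $n$. Let $n\to\infty$.
\end{proof}

We can now finish the proof of statement (i). Given $0<h'<h\le1$, apply Proposition~\ref{prop:main} to both values with one sufficiently small $\eps$. This gives $|\kappa_h(e)-\kappa_{h'}(e)|\le Ch^\delta$. Hence $\kappa(e)$ exists and $|\kappa_h(e)-\kappa(e)|\le Ch^\delta$. The zero sequence shows that $\kappa_h(e)\ge0$, and Lemma~\ref{lem:finite} with $h=m=1$ shows that $\kappa_1(e)\le C$. So $0\le\kappa(e)\le C$. Taking $h=\ell^{-1/9}=\eps^{2/27}$ in Proposition~\ref{prop:main}, we obtain
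\begin{equation}\label{eq:mu}
\big|\mu_\eps(e)-1+\kappa(e)\eps^{4/3}\big|\le C\eps^{4/3+(2\theta-1)/54},
\end{equation}
uniformly in $e$.

It remains to pass from $\mu_\eps$ to $s_\eps$. Let $v$ attain the maximum in the definition of $s_\eps(e)$. Then
\begin{equation}\label{eq:sandwich}
1/\mu_\eps(e)\le s_\eps(e)\le1/\mu_\eps(v).
\end{equation}
Also $v\cdot e\ge\mu_\eps(v)/\mu_\eps(e)\ge1-C\eps^{4/3}$ by~\eqref{eq:mu}, so $|v-e|\le C\eps^{2/3}$. For any $\eta\le1/4$, subadditivity gives $|\mu_\eta(v)-\mu_\eta(e)|\le2|v-e|$. Using~\eqref{eq:mu} at the amplitude $\eta=\eps^{9/20}/4$, we find
\[
|\kappa(v)-\kappa(e)|\le C\eta^{-4/3}\eps^{2/3}+C\eta^{(2\theta-1)/54}\le C\eps^{(2\theta-1)/120}.
\]
Thus both ends of~\eqref{eq:sandwich} equal $1+\kappa(e)\eps^{4/3}+O(\eps^{4/3+(2\theta-1)/120})$, which proves statement (i).

\subsection{Proof of statement (ii)}

If $K(0)=0$, the fields $\xi_b$ vanish and $\kappa(e)=0$. Assume that $K(0)>0$. We use a path in a strip of width $2$ which, in each period of duration $L$, takes the better of two routes. By the supremum formula in~\eqref{eq:M}, it is enough to consider one period.

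Let $n\ge L$ be a multiple of $4$, let $h=L/n$, and fix a unit vector $u\in\R^{d-1}$. The first route is the zero sequence. The second is
\[
y_b=\frac4n\min\{b,n-b\}\,u ,
\]
and its cost is $\sum_b|v_b|^2/(2h)=8/L$. At least $n/2$ of its points satisfy $|y_b|\ge1$, and there $K(y_b)=0$. So the difference between the two gains, $G=\sqrt h\sum_b(\xi_b(y_b)-\xi_b(0))$, is a centred Gaussian variable with variance
\[
2h\sum_b\big(K(0)-K(y_b)\big)\ge LK(0).
\]
The gain of the first route has mean zero. Therefore
\[
\kappa_{L/n}(e)\ge\frac{\E M_{n,h}}L\ge\frac1L\Big(\E\max\{G,0\}-\frac8L\Big)\ge\frac1{L^2}\Big(\sqrt{\frac{L^3K(0)}{2\pi}}-8\Big).
\]
Choose $L^3=2048\pi/K(0)$ and let $n\to\infty$. This gives $\kappa(e)\ge24/L^2\ge K(0)^{2/3}/15$, since $(2048\pi)^{2/3}<360$.

\subsection{Proof of statement (iii)}\label{ssec:iii}

Let $0<\theta<1/2$. We again choose between two routes, but now in a very thin strip.

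The Weierstrass function $F(t)=\sum_{j\ge0}2^{-j\theta}\cos(2^jt)$ is $\theta$-H\"older. For $0<w\le1$, choose $j$ with $2^jw\in(1/2,1]$. The Fourier coefficient at frequency $2^j$ shows that
\[
\int_0^{2\pi}|F(t+w)-F(t)|\,dt\ge\pi2^{-j\theta}|e^{i2^jw}-1|\ge cw^\theta .
\]
Fix a unit vector $u\in\R^{d-1}$ and a large constant $L$. Multiply $F(Ly\cdot u)$ by a smooth cutoff that equals a small positive constant near the origin. We obtain a $\theta$-Hölder function $g$, supported in $\{|y|\le1/16\}$, with $|g|\le1$ and
\begin{equation}\label{eq:rough}
\int|g(y+wu)-g(y)|\,dy\ge cw^\theta\qquad\mbox{for all small }w>0.
\end{equation}
Let $\chi:\R\to[0,1]$ be smooth, nonzero and supported in $[-1/16,1/16]$. Put $\varphi(x,y)=\chi(x)g(y)$.

Take a Poisson process of intensity $1$ in $\R^d$ with independent uniform signs $\sigma_p$, and keep the points that have no other point within distance $1/4$. Define $V=0$ and $a(z)=\sum_p\sigma_p\varphi(z-p)$, where the sum runs over the points kept. The summands have disjoint supports, and $a(z)$ depends only on the marked process within distance $3/8$ of $z$. So (A1)--(A3) hold for some $\Lambda$.

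Let $\gamma_0$ be the segment from $0$ to $3e$, and let $\gamma_1$ be the polygon with vertices $0$, $(1,wu)$, $(2,wu)$ and $3e$. Then $\Delta(\gamma_1)\le w^2$, and both gains have mean zero. Consider the event that the ball of radius $5$ about the origin contains exactly one Poisson point $p=(x,y)$, and that $5/4\le x\le7/4$ and $|y|\le1$. It has constant probability, and given it, $p$ is uniform in this region. On this event,
\[
|I(\gamma_1)-I(\gamma_0)|=|g(wu-y)-g(-y)|\int\chi .
\]
By~\eqref{eq:rough},
\[
\E\max\{I(\gamma_0),I(\gamma_1)\}=\tfrac12\E|I(\gamma_1)-I(\gamma_0)|\ge cw^\theta .
\]
Equation~\eqref{eq:linear} holds for every $\theta$, and it gives
\[
3\mu_\eps(e)\le\E T_\eps(0,3e)\le3+w^2-c\,\eps w^\theta+C\eps^2 .
\]
Take $w$ to be a small constant multiple of $\eps^{1/(2-\theta)}$. Then $\mu_\eps(e)\le1-c\,\eps^{2/(2-\theta)}$ for small $\eps$. Statement (iii) follows, since $s_\eps(e)\ge1/\mu_\eps(e)$ and $2/(2-\theta)<4/3$.

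\subsection{Proof of Corollary~\ref{cor:dichotomy}}

Let $\Sigma(k)$, for $k\in\R^d$, be the Fourier transform of the matrix covariance function of the $\R^{d+1}$-valued field $(a,V)$. It is Hermitian and positive semidefinite. It is real analytic in $k$, because the covariance has compact support. Consider the function
\[
P(e,k)=(1,e)^{\mathsf T}\,\Sigma(k)\,(1,e)
\]
on the connected analytic manifold $\{(e,k):|e|=1,\ k\cdot e=0\}$. For fixed $e$ it is the Fourier transform of $K_e$. By statement (ii) and the bound $|K_e|\le K_e(0)$, if $\kappa(e)=0$ then $P(e,\cdot)$ vanishes identically.

Suppose that (a) fails. Then $P$ vanishes on a set of positive measure, and by analyticity it vanishes everywhere. Since $\Sigma(k)$ is positive semidefinite, it annihilates $(1,e)$ and $(1,-e)$ for every unit vector $e\perp k$. Hence it annihilates $(1,0)$, and also $(0,v)$ for every $v\perp k$.

The first fact gives $\E a(0)^2=0$, so $a\equiv0$ almost surely. For the second, let $\psi$ be a test function, let $e_1,\dots,e_d$ be the standard basis, and put $v=k_ie_j-k_je_i$, which is orthogonal to $k$. Then
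\[
\E\Big(\int(V_j\,\partial_i\psi-V_i\,\partial_j\psi)\Big)^2=(2\pi)^{-d}\int|\hat\psi(k)|^2\,(0,v)^{\mathsf T}\Sigma(k)(0,v)\,dk=0 .
\]
Using a countable dense family of test functions, we see that $V$ is almost surely curl-free, and therefore a gradient.

Conversely, suppose that $a\equiv0$ and that $V$ is a gradient. Then all curves in $\CN$ have the same gain as the straight segment, and this gain has mean zero. By~\eqref{eq:linear}, $\mu_\eps(e)=1+O(\eps^2)$ uniformly in $e$. It follows that $s_\eps(e)=1+O(\eps^2)$ and $\kappa\equiv0$, so (a) fails. \qed

\section{Open problems}

Theorem~\ref{thm:main} expresses the coefficient through a Gaussian variational problem, which we cannot solve in closed form. It would be interesting to prove the replica bounds on this coefficient proposed in~\cite{MK08}, and to find the true order of the next term in the expansion of $s_\eps$.

We have not treated the borderline exponent $\theta=1/2$. The example in Subsection~\ref{ssec:iii} is anisotropic, and we expect that much less regularity is needed when the medium also decorrelates at small scales. Is there a natural condition of this kind that covers two-phase materials, or flows with the Kolmogorov exponent $1/3$?

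Finally, our media do not depend on time, and their range of dependence is finite. Does the expansion persist for flows that evolve in time, and what is the slowest decay of correlations under which it holds?

\end{document}
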